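\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Critical bounds for the non-cutoff Boltzmann equation]{Critical $L^3$ bounds exclude blow-up for the non-cutoff Boltzmann equation in the whole space}
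\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of arbitrary size with polynomial velocity tail to the non-cutoff Boltzmann equation in the whole space, for $-1<\gamma\le1$ and $0<s<1$. We prove a theorem of Escauriaza--Seregin--\v{S}ver\'ak type: if the scaling-critical weighted norm $L^\infty_tL^3_xL^\infty_v$ of the perturbation of a Maxwellian is at most $M$, however large, then the solution obeys a weighted pointwise bound $\exp(CM^C)$, uniformly in time. Vacuum is allowed, and no pointwise bound on the hydrodynamic quantities is assumed. Hence, along a sequence of times approaching a singularity, the critical norm grows at least like a power of $|\log(T-t)|$. At a singularity with bounded weak $L^3$ norm, the mass concentrates at all scales, and the $L^3$ norm of the density grows at least like $|\log(T-t)|^{1/3}$. The proof is a De Giorgi iteration in $L^1$ in which compensated integrability takes the place of hypoellipticity.
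\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns large solutions of the Cauchy problem
\begin{equation}\label{BE}
\pa_tF+v\cdot\na_xF=Q(F,F),\qquad F(0,x,v)=F_0(x,v),
\end{equation}
for a particle density $F(t,x,v)\ge0$ with $x,v\in\R^3$. The collision operator is
\[
Q(G,F)(v)=\int_{\R^3}\int_{\S^2}B(v-u,\sigma)\big[G(u')F(v')-G(u)F(v)\big]\,d\sigma du,
\]
with
\[
v'=\frac{v+u}2+\frac{|v-u|}2\sigma,\qquad u'=\frac{v+u}2-\frac{|v-u|}2\sigma .
\]
We take $B=|v-u|^\ga b(\cos\theta)$, supported in $0<\theta\le\pi/2$, where $\theta$ is the angle between $v-u$ and $\sigma$. For some positive constants $c_b,C_b,\theta_*$, the function $\varpi(\theta):=\sin\theta\,b(\cos\theta)\ge0$ is assumed to satisfy
\begin{equation}\label{kernel}
\varpi(\theta)\le C_b\theta^{-1-2s}\ \text{ on }(0,\pi/2],\qquad
\varpi(\theta)\ge c_b\theta^{-1-2s}\ \text{ on }(0,\theta_*].
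\end{equation}

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. Cao--Duan--Li \cite{CDL} showed that $F=\mu+g$ exists for all time if $g(0)$ is small in a polynomially weighted $H^2_xL^2_v$ norm. Whether a large perturbation can produce a singularity is the main open problem for \eqref{BE}. The equation is invariant under
\begin{equation}\label{scaling}
F\mapsto F_\la(t,x,v):=\la^{-1}F(t/\la,x/\la,v),\qquad \la>0,
\end{equation}
and the only Lebesgue norm in $x$ which this scaling preserves is $L^3_x$. We show that a bound on $g$ at this critical level, without any smallness, prevents blow-up.

We fix some notation. Put $\jb v=\sqrt{1+|v|^2}$ and $\|f\|_{L^\infty_{v,k}}=\sup_v\jb v^k|f(v)|$. Throughout the paper,
\begin{equation}\label{param}
-1<\ga\le1,\qquad 0<s<1,\qquad m\ge6,\qquad k\ge 200\,m/s,
\end{equation}
and $c,C$ denote positive constants which depend only on $B$, $m$ and $k$. The potential $r^{-p}$ gives $\ga=1-4/p$ and $s=1/p$, so every $p>2$ is included. We write
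\[
h(t,x):=\|F(t,x,\cdot)\|_{L^\infty_{v,k}},\qquad \rho(t,x):=\int_{\R^3}F(t,x,v)\,dv .
\]
By a \emph{classical solution on $[0,T)$} we mean a function $0\le F\in C^1([0,T)\times\R^6)$ which is $C^2$ in $v$, satisfies \eqref{BE} pointwise, and has $h$ bounded on $[0,T']\times\R^3$ for each $T'<T$. These properties are used only qualitatively. No lower bound on $F$ is assumed.

Our first result is the following a priori estimate.

\begin{theorem}\label{thm1}
Assume \eqref{kernel} and \eqref{param}. Let $F$ be a classical solution on $[0,T)$, with $0<T\le\infty$. Suppose that for some $\La>0$ and $M\ge1$,
\begin{equation}\label{hyp1}
\|F_0\|_{L^\infty_xL^\infty_{v,m}}\le\La,\qquad \sup_{0\le t<T}\big\|(h(t)-\La)_+\big\|_{L^3_x}\le M .
\end{equation}
Then
\begin{equation}\label{concl1}
\sup_{0\le t<T}\|F(t)\|_{L^\infty_xL^\infty_{v,m}}\le \La\exp(CM^C).
\end{equation}
In particular, if $F=\mu+g$ and $\sup_{t<T}\|g(t)\|_{L^3_xL^\infty_{v,k}}\le M$, then \eqref{concl1} holds with $\La=\|\mu\|_{L^\infty_{v,k}}+\|g(0)\|_{L^\infty_xL^\infty_{v,m}}$.
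\end{theorem}

The estimate is invariant under \eqref{scaling} and does not depend on $T$. Since $m\ge6$, it bounds the mass, energy and entropy densities from above at every point.

We call $T<\infty$ a \emph{singular time} if the left-hand side of \eqref{concl1} is infinite. This terminology is supported by two results of Golding--Henderson--Silvestre. By \cite[Theorem 1.1]{GHS}, there is $m_0=m_0(B)$ such that for $k>m_0$,
\begin{equation}\label{GHS}
\|F(t)\|_{L^\infty_xL^\infty_{v,k}}\le\|F_0\|_{L^\infty_xL^\infty_{v,k}}\exp\Big(C\int_0^t\|F(\tau)\|_{L^\infty_xL^\infty_{v,3+\ga}}d\tau\Big).
\end{equation}
By \cite[Theorem 1.3]{GHS}, if $\ga<0$ and $k$ is large, the integral in \eqref{GHS} diverges at a finite maximal time of existence. So for soft potentials Theorem \ref{thm1} is a continuation criterion. For $\ga\ge0$ we claim only the a priori bound. In both cases the explicit dependence on $M$ gives a rate.

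\begin{corollary}\label{cor}
Assume \eqref{kernel}, \eqref{param} and $k>m_0$. There is $c>0$ such that if $T$ is a singular time of a classical solution, then for every $\La>0$,
\[
\limsup_{t\to T}\frac{\|(h(t)-\La)_+\|_{L^3_x}}{|\log(T-t)|^{c}}=\infty .
\]
\end{corollary}

A singularity which is self-similar with respect to \eqref{scaling} is expected to leave a profile of size $1/|x|$. This belongs to weak $L^3$ and just fails to belong to $L^3$. Our second result treats this borderline class, and its conclusion involves the macroscopic density alone.

\begin{theorem}\label{thm2}
Assume \eqref{kernel} and \eqref{param}. There is $C>0$ with the following property. Let $T$ be a singular time of a classical solution $F$, and suppose that for some $\La>0$ and $M\ge1$,
\begin{equation}\label{hyp2}
\|F_0\|_{L^\infty_xL^\infty_{v,m}}\le\La,\qquad \sup_{0\le t<T}\ \sup_{\la\ge\La}\ \la^3\,|\{x:h(t,x)>\la\}|\le M^3 .
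\end{equation}
Put $\eta=(2M)^{-C}$. Then for every $t\in[0,T)$,
\begin{equation}\label{concl2}
\sup_{x_0\in\R^3}\int_{B_r(x_0)}\rho(t,x)\,dx>\eta r^2\qquad\text{whenever}\quad \frac{T-t}{\eta}\le r\le\frac1\La .
\end{equation}
Moreover,
\begin{equation}\label{concl3}
\liminf_{t\to T}\frac{\|(\rho(t)-\La)_+\|_{L^3_x}}{|\log(T-t)|^{1/3}}\ge c\eta .
\end{equation}
\end{theorem}

The power $1/3$ in \eqref{concl3} is the one given by the self-similar density $(T-t+|x|)^{-1}$.

\begin{remark}
These results do not decide whether singularities exist. The proof does not reach $\ga\le-1$, and it uses the supremum in $v$ in the definition of $h$. We have not tried to optimize $k$.
\end{remark}

Near a Maxwellian, global solutions without cutoff were obtained for Gaussian tails by Gressman--Strain \cite{GS} and Alexandre--Morimoto--Ukai--Xu--Yang \cite{AMUXY}. Polynomial tails were treated on the torus by Gualdani--Mischler--Mouhot \cite{GMM} for hard spheres and by Alonso--Morimoto--Sun--Yang \cite{AMSY} without cutoff. The whole space was treated by Carrapatoso--Gervais \cite{CG} and in \cite{CDL}. For large data there are the renormalized solutions of Alexandre--Villani \cite{AV}. Singularities have recently been constructed for the unphysical exponents $\ga>\sqrt3$, first for the Landau equation \cite{BCGJVY} and then for the Boltzmann equation \cite{JSWZZ,VH}. In the opposite direction, Zhu \cite{Zhu} proved global pointwise bounds for hard spheres in one space dimension.

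For large solutions in three dimensions the regularity theory is conditional. Silvestre \cite{Si} and Imbert--Silvestre \cite{IS} derived boundedness and smoothness from pointwise bounds on the mass, energy and entropy densities. These hypotheses were relaxed by Henderson--Snelson--Tarfulea \cite{HST} and by Fern\'andez-Real--Ros-Oton--Weidner \cite{FRW}. All these criteria require a bound in $L^\infty_{t,x}$, which is subcritical for \eqref{scaling}. The closest result to ours is \eqref{GHS}. Its norm $L^1_tL^\infty_x$ is one end of the critical family $L^q_tL^p_x$, $1/q+3/p=1$, and Theorem \ref{thm1} is the other end. Our velocity weight is much larger than that of \cite{GHS}. A concentration criterion in the cutoff case can be found in \cite{HJKLP}.

The end point $q=\infty$ is special because the norm does not become small on short time intervals. For the Navier--Stokes equations this case is the theorem of Escauriaza--Seregin--\v{S}ver\'ak \cite{ESS}, which Tao \cite{Tao} made quantitative with a triple exponential bound. Theorem \ref{thm2} is modelled on the concentration results of Barker--Prange \cite{BP}. The strategy of showing concentration at many scales and then counting the scales in $L^3$ comes from \cite{Tao,BP}. We do not know of an earlier end point theorem of this kind for the non-cutoff equation.

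Two obstacles have to be overcome. First, the gain and loss terms cannot be separated, and without pointwise upper and lower bounds on $\rho$ the equation is not uniformly hypoelliptic. So we have neither Duhamel's formula nor the coercivity used in the De Giorgi arguments of \cite{AMSYb,Cao,OS}. We work instead with the mass, momentum and energy of the excess $(F-\la\jb v^{-m})_+$. Collisions within the excess cannot increase its mass or energy, however frequent they are. The angular singularity makes the other collisions dissipative, up to an error which is small when the level set is small in $v$ (Lemma \ref{key}). The moments of the excess therefore form a positive tensor with controlled divergence. Serre's compensated integrability \cite{Se1,Se2} then gives the superlinear gain needed for an iteration. Serre applied his inequality to the moments of $F$ itself. The idea of applying an interaction estimate to an excess appears in one dimension in \cite{Zhu}.

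Second, smallness has to be produced from a large norm. At each time, the $L^3$ bound leaves a scale at which the mass is not concentrated. Local conservation of mass carries this information backward in time, and so plays the role that backward uniqueness has in \cite{ESS}. Smallness then passes to all finer scales, because the excess disperses while the hypothesis confines it to a set of bounded measure in $x$.

\section{Preliminaries}

We begin with the geometry of collisions. For $v\ne u$ put $n=(v-u)/|v-u|$ and $\sigma=\cos\theta\,n+\sin\theta\,\om$, where $\om$ runs over the unit circle orthogonal to $v-u$. Then $b\,d\sigma=\varpi(\theta)\,d\theta d\om$. For $z\neq u$ and a unit vector $\om\perp z-u$ we also write
\[
z_\theta:=z+|z-u|\tan(\theta/2)\,\om .
\]
A collision invariant is a linear combination of $1,v_1,v_2,v_3,|v|^2$. The next identities are standard. The first is the change of variables in the cancellation lemma of \cite{ADVW}.

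\begin{lemma}\label{change}
Fix $\theta\in(0,\pi/2]$. For measurable $\Phi,\Psi\ge0$ and every collision invariant $\varphi$,
\begin{align}
\iint|v-u|^\ga\Phi(v,v')\,d\om dv&=\cos^{-3-\ga}(\theta/2)\iint|z-u|^\ga\Phi(z_\theta,z)\,d\om dz,\label{cv1}\\
\iint|v-u|^\ga\Psi(v')\,d\om du&=2\pi\sin^{-3-\ga}(\theta/2)\int|v-y|^\ga\Psi(y)\,dy,\label{cv2}\\
\iint|z-u|^\ga\Psi(z_\theta)\,d\om du&=2\pi\tan^{-3-\ga}(\theta/2)\int|z-y|^\ga\Psi(y)\,dy,\label{cv3}\\
\int\big(\varphi(v')-\varphi(v)\big)\,d\om&=2\pi\sin^2(\theta/2)\big(\varphi(u)-\varphi(v)\big).\label{inv}
\end{align}
\end{lemma}

\begin{proof}
Let $W=|v-u|$ and
\[
n'=\cos(\theta/2)\,n+\sin(\theta/2)\,\om,\qquad \om'=-\sin(\theta/2)\,n+\cos(\theta/2)\,\om .
\]
Then $v'=u+W\cos(\theta/2)n'=v+W\sin(\theta/2)\om'$. The measure $dn\,d\om$ on orthonormal pairs is preserved by $(n,\om)\mapsto(n',\pm\om')$, and each of its marginals is $2\pi$ times the surface measure. Using polar coordinates for $v-u$, respectively $z-u$, and rescaling the radius, we obtain \eqref{cv1}--\eqref{cv3}. Finally, $\varphi(v')$ is an affine function of $\sigma$, equal to $\varphi(v)$ at $\sigma=n$ and to $\varphi(u)$ at $\sigma=-n$. The mean of $\sigma$ over $\om$ is $\cos\theta\,n$, which gives \eqref{inv}.
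\end{proof}

Let $Q_\ep$ be the operator with the angles $\theta<\ep$ removed. If $\jb v^6f_1$, $\jb v^6f_2$ and $\psi$ are bounded, then
\begin{equation}\label{weak}
\int Q_\ep(f_1,f_2)\psi\,dv=\iint f_1(u)f_2(v)|v-u|^\ga\int_\ep^{\pi/2}\!\!\int\varpi\big(\psi(v')-\psi(v)\big)\,d\om d\theta\,dudv .
\end{equation}
By \eqref{cv1}, this means that
\begin{equation}\label{strong}
Q_\ep(f_1,f_2)(z)=\int f_1(u)|z-u|^\ga\int_\ep^{\pi/2}\!\!\int\varpi\Big(\frac{f_2(z_\theta)}{\cos^{3+\ga}(\theta/2)}-f_2(z)\Big)\,d\om d\theta\,du .
\end{equation}
If $f_2$ is bounded and $C^2$, then Taylor's formula, the symmetry $\om\mapsto-\om$ and \eqref{kernel} give
\begin{align}\label{taylor}
&\int_0^{\pi/2}\varpi\,\Big|\int\Big(\frac{f_2(z_\theta)}{\cos^{3+\ga}(\theta/2)}-f_2(z)\Big)d\om\Big|\,d\theta\notag\\
&\qquad\le C_{f_2}\int_0^{\pi/2}\varpi\min\{1,\jb{z-u}^2\theta^2\}\,d\theta\le C_{f_2}\jb{z-u}^{2s}.
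\end{align}
The constant is locally uniform in $z$, and uniform if $\na^2f_2$ is bounded. Since $3+\ga+2s<6$, for a classical solution and fixed $(t,x)$ the functions $Q_\ep(F,F)$ converge locally uniformly in $v$. As usual, $Q(F,F)$ is understood as this limit.

Take $\psi(v)=\psi_0(v/j)$ in \eqref{weak}, where $\psi_0\in C_c^\infty$ and $\psi_0(0)=1$. The integral in $\om$ is $O(\theta^2\jb{v-u}^2/j)$. Letting $\ep\to0$ and $j\to\infty$, we see that classical solutions satisfy, in the sense of distributions,
\begin{equation}\label{mass}
\pa_t\rho+\na_x\cdot\int vF\,dv=0 .
\end{equation}

The following inequality is the only external result used in the proofs of the two theorems.

\begin{lemma}[Serre \cite{Se1,Se2}]\label{serre}
Let $\A$ be a bounded, compactly supported field of symmetric positive semi-definite $4\times4$ matrices on $\R^4$, whose row-wise divergence is a finite measure. Then
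\[
\int_{\R^4}(\det\A)^{1/3}\le C\,\|\operatorname{Div}\A\|_{\mathcal M}^{4/3},
\]
where $\|\cdot\|_{\mathcal M}$ is the total variation and $C$ is an absolute constant.
\end{lemma}

For a bounded, compactly supported function $g(v)\ge0$, set
\[
\A[g]=\int(1,v)\otimes(1,v)\,g\,dv,\qquad D[g]=(\det\A[g])^{1/3}.
\]
The functional $D$ is nondecreasing in $g$ and homogeneous of degree $4/3$.

\begin{lemma}\label{det}
Let $\varrho=\int g\,dv>0$. Then $D[g]\ge c\varrho^2\|g\|_\infty^{-2/3}$. If moreover $g\ge\ell>0$ on a set $E$, then $D[g]\ge c\varrho^{1/3}\ell\,|E|^{5/3}$.
\end{lemma}

\begin{proof}
Let $\bar v=\varrho^{-1}\int vg\,dv$ and $P[g]=\int(v-\bar v)\otimes(v-\bar v)g\,dv$. Then $\det\A[g]=\varrho\det P[g]$. By Chebyshev's inequality, the ellipsoid
\[
\{v:(v-\bar v)\cdot P[g]^{-1}(v-\bar v)\le6/\varrho\}
\]
carries at least half of the mass of $g$. Its volume is $C\varrho^{-3/2}(\det P[g])^{1/2}$, so
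\[
\det P[g]\ge c\varrho^5\|g\|_\infty^{-2}.
\]
This is the first claim. Since $\xi\cdot P[g]\xi=\min_{\tau\in\R}\int(\xi\cdot v-\tau)^2g\,dv$, the matrix $P[g]$ is nondecreasing in $g$. Hence $\det P[g]\ge\det P[\ell\one_E]\ge c\ell^3|E|^5$, which is the second claim.
\end{proof}

The last lemma of this section counts the scales at which a function in $L^3$ can concentrate.

\begin{lemma}\label{hardy}
If $0\le\phi\in L^3(\R^3)$, then
\[
\sum_{j\in\Z}\Big(4^j\sup_{x_0}\int_{B_{2^{-j}}(x_0)}\phi\,dx\Big)^3\le C\|\phi\|_{L^3}^3 .
\]
\end{lemma}

\begin{proof}
Let $\phi^*$ be the decreasing rearrangement of $\phi$, let $\phi^{**}(V)=V^{-1}\int_0^V\phi^*$, and let $V_j=|B_{2^{-j}}|$. As $\phi^{**}$ is nonincreasing, the $j$-th term is at most
\[
CV_j\phi^{**}(V_j)^3\le C\int_{V_{j+1}}^{V_j}(\phi^{**})^3dV .
\]
Sum over $j$ and use Hardy's inequality $\|\phi^{**}\|_{L^3}\le\frac32\|\phi\|_{L^3}$.
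\end{proof}

\section{Estimates on level sets}

From now on we put
\begin{equation}\label{expo}
w(v)=\jb v^{-m},\qquad N=\frac{8m}s,\qquad \nu=\min\Big\{\frac34,\,1+\frac\ga3\Big\},\qquad \al=\frac{1+\nu}2 .
\end{equation}
Because $\ga>-1$, we have $2/3<\nu\le3/4$ and $5/6<\al\le7/8$.

\subsection{The collision term}
In this subsection $(t,x)$ is fixed. We let $f(v)\ge0$ be a $C^2$ function with $h=\|f\|_{L^\infty_{v,k}}<\infty$, and we take $1\le a<a+\de\le2$. Define
\[
A=\{f>(a+\de)w\},\qquad A'=\{f>(a+\de/2)w\},\qquad R=\max\{1,h\}^{1/(k-m)} .
\]
Then $A\subset A'\subset\{f>w\}\subset\{\jb v\le R\}$, and the set $\{f>w\}$ is empty if $h\le1$.

\begin{lemma}\label{key}
Let $\varphi$ be a collision invariant with $\jb v^2\le\varphi\le3\jb v^2$. Then
\begin{equation}\label{keyest}
\int_AQ(f,f)\varphi\,dv\le C\de^{-3/s}R^{3m/s+m+8}\int_Af(v)\int_{A'}|v-y|^\ga\,dydv .
\end{equation}
\end{lemma}

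\begin{proof}
Write $f=g+l$ with $l=\min\{f,(a+\de)w\}$, so that $g=0$ outside $A$ and $l\le2w$. Let $\psi=\varphi\one_A$. The left-hand side of \eqref{keyest} is the limit as $\ep\to0$ of
\[
I_1+I_2+I_3+I_4:=\int\big[Q_\ep(g,g)+Q_\ep(l,g)+Q_\ep(g,l)+Q_\ep(l,l)\big]\psi\,dv .
\]
Denote by $J$ the double integral on the right of \eqref{keyest}. For a relative speed $W$, define
\[
\theta_0=\frac{\ka}{\jb W},\qquad \ka=c_0(\de R^{-m})^{1/(2s)} .
\]
Here $c_0\le\frac12\min\{1,\theta_*\}$ is a small constant, to be fixed below. By \eqref{kernel},
\begin{equation}\label{big}
\int_{\theta_0}^{2\theta_0}\varpi\,d\theta\ge c\,c_0^{-2s}\de^{-1}R^m\jb W^{2s},
\end{equation}
with $c$ independent of $c_0$. We shall also use that for $v\in A$ and $W=|v-u|$,
\begin{equation}\label{cost}
l(u)\theta_0^{-6}\le C\ka^{-6}R^6,\qquad\text{and}\qquad\int_0^{\pi/2}\theta^{6}\,\theta^{-3-\ga}\varpi\,d\theta<\infty .
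\end{equation}
The first bound holds since $m\ge6$, and the second since $\ga+2s<3$.

\smallskip
\noindent{\it The term $I_1$.} For $v\in A$ we have $\psi(v')-\psi(v)\le\varphi(v')-\varphi(v)$. The right-hand side of \eqref{inv} is antisymmetric in $(u,v)$, so \eqref{weak} gives $I_1\le0$.

\smallskip
\noindent{\it The term $I_2$.} By \eqref{weak}, with $W=|v-u|$,
\[
I_2=\iint l(u)g(v)W^\ga K_\ep\,dudv,\qquad K_\ep=\int_\ep^{\pi/2}\!\!\int\varpi\big(\psi(v')-\varphi(v)\big)\,d\om d\theta .
\]
Let $v\in A$. If $|v'-v|=W\sin(\theta/2)>2R$, then $v'\notin A$ and the integrand is negative. We discard these angles. The remaining set of angles $\Theta$ contains $[\theta_0,2\theta_0]$, and on it we use
\[
\psi(v')-\varphi(v)\le\varphi(v')-\varphi(v)-\big(1-\one_A(v')\big).
\]
By \eqref{inv}, the contribution of $\varphi(v')-\varphi(v)$ is at most
\[
C\varphi(u)\int_\Theta\theta^2\varpi\,d\theta\le C(R^2+W^2)\min\{1,(R/W)^{2-2s}\}\le CR^2\jb W^{2s}.
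\]
Thus $K_\ep\le CR^2\jb W^{2s}$ for all $\ep$. If $\ep<\theta_0$ and $c_0$ is small enough, then \eqref{big} gives the better bound
\begin{align*}
K_\ep&\le CR^2\jb W^{2s}-\int_{\theta_0}^{2\theta_0}\!\!\int\varpi\big(1-\one_A(v')\big)\,d\om d\theta\\
&\le\int_{\theta_0}^{2\theta_0}\!\!\int\varpi\one_A(v')\,d\om d\theta
\le\theta_0^{-6}\int_0^{\pi/2}\!\!\int\theta^6\varpi\one_A(v')\,d\om d\theta .
\end{align*}
The function $l(u)g(v)W^\ga\jb W^{2s}$ is integrable, so Fatou's lemma applies to the upper limit. Using \eqref{cost} and then \eqref{cv2}, we get
\[
\limsup_{\ep\to0}I_2\le C\ka^{-6}R^6J .
\]

\smallskip
\noindent{\it The terms $I_3$ and $I_4$.} By \eqref{strong}, with $W=|z-u|$,
\[
I_3=\int_A\varphi(z)\int g(u)W^\ga\widetilde K_\ep\,dudz,\qquad
I_4=\int_A\varphi(z)\int l(u)W^\ga\widetilde K_\ep\,dudz,
\]
where
\[
\widetilde K_\ep=\int_\ep^{\pi/2}\!\!\int\varpi\Big(\frac{l(z_\theta)}{\cos^{3+\ga}(\theta/2)}-l(z)\Big)\,d\om d\theta .
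\]
On $A$ we have $l=(a+\de)w$, and everywhere
\[
l\le(a+\de)w-\frac\de2\,w\,(1-\one_{A'}).
\]
Hence \eqref{taylor} with $f_2=w$ shows that for $z\in A$,
\begin{equation}\label{Kt}
\widetilde K_\ep\le C\jb W^{2s}-\frac\de2\int_\ep^{\pi/2}\!\!\int\varpi\,w(z_\theta)\big(1-\one_{A'}(z_\theta)\big)\,d\om d\theta .
\end{equation}
In $I_3$ both $u$ and $z$ lie in $A$, so $W\le2R$ and $\varphi(z)\le3R^2$. Dropping the negative term in \eqref{Kt}, we obtain $I_3\le CR^4J$.

For $I_4$ we keep the angles $\theta_0\le\theta\le2\theta_0$ in \eqref{Kt}. For these, $|z_\theta-z|\le W\theta\le1$, and therefore $w(z_\theta)\ge(2R)^{-m}$. If $c_0$ is small enough, \eqref{big} implies
\[
\pi\de(2R)^{-m}\int_{\theta_0}^{2\theta_0}\varpi\,d\theta\ge C\jb W^{2s},
\]
with the constant $C$ of \eqref{Kt}. This fixes $c_0$. Consequently, for $\ep<\theta_0$,
\[
\widetilde K_\ep\le\theta_0^{-6}\int_0^{\pi/2}\!\!\int\theta^6\varpi\one_{A'}(z_\theta)\,d\om d\theta .
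\]
We apply Fatou's lemma, \eqref{cost} and \eqref{cv3}. Since $\varphi\le3R^{m+2}f$ on $A$, the result is
\[
\limsup_{\ep\to0}I_4\le C\ka^{-6}R^{m+8}J .
\]
As $\ka^{-6}=C\de^{-3/s}R^{3m/s}$, the four bounds give \eqref{keyest}.
\end{proof}

We now express this estimate through the determinant. Write
\begin{equation}\label{notation}
g_a=(f-aw)_+,\qquad D_a=D[g_a],\qquad e_a=\int\jb v^2g_a\,dv,\qquad H=h\one_{\{h>1\}},
\end{equation}
and $\rho=\int f\,dv$.

\begin{lemma}\label{source}
For $\varphi$ as in Lemma \ref{key},
\begin{equation}\label{S}
\int_AQ(f,f)\varphi\,dv\le S:=C\de^{-N}\min\big\{D_a^\al H^{1/3},\ H\rho^{1/2}\big\}.
\end{equation}
In addition,
\begin{equation}\label{ea}
e_a\le CD_a^{1/2}H^{1/2},\qquad e_a\le\int\jb v^3g_a\,dv\le CH\rho^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $h>1$. By \eqref{param},
\begin{equation}\label{RN}
R^N\le h^{8/199}\le h^{2/45}\le h^{\nu/15}.
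\end{equation}
Let $\varrho=\int g_a\,dv$. On $A$ we have $f\le2g_a/\de$. For $v\in A$, the integral $\int_{A'}|v-y|^\ga dy$ is at most $CR^\ga|A'|$ if $\ga\ge0$, and at most $C|A'|^{1+\ga/3}$ if $\ga<0$. Since $|A'|\le CR^3$, in both cases it is at most $CR^2|A'|^\nu$. So Lemma \ref{key} gives
\begin{equation}\label{mid}
\int_AQ(f,f)\varphi\,dv\le C\de^{-3/s-1}R^{3m/s+m+10}\varrho\,|A'|^\nu .
\end{equation}

We have $g_a\le h$, and $g_a\ge\frac\de2R^{-m}$ on $A'$. Raise the two inequalities of Lemma \ref{det} to the powers $\frac12-\frac\nu{10}$ and $\frac{3\nu}5$, whose sum is $\al$, and multiply them. This yields
\[
\varrho\,|A'|^\nu\le C\de^{-1}R^mD_a^\al\,h^{1/3-\nu/15}.
\]
As $3m/s+2m+10\le N$, the first bound in \eqref{S} follows from \eqref{mid} and \eqref{RN}.

Next, $\varrho\le\rho\le Ch$, so $R^N\varrho\le Ch\rho^{1/2}$. Together with \eqref{mid} and $|A'|^\nu\le CR^3$, this proves the second bound in \eqref{S}. It also proves the second bound in \eqref{ea}. Finally, Lemma \ref{det} gives
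\[
e_a\le R^2\varrho\le CR^2h^{1/3}D_a^{1/2}\le Ch^{1/2}D_a^{1/2}.\qedhere
\]
\end{proof}

\subsection{Space-time estimates}
We say that a classical solution on $[0,T)$ is \emph{$M$-normalized} if $M\ge1$ and
\begin{equation}\label{norm}
F_0\le w,\qquad |\{x:h(t,x)>\la\}|\le M^3\la^{-3}\quad\text{for all }\la\ge1,\ 0\le t<T .
\end{equation}
If $F$ is $M$-normalized, then so is $F_\la$ on $[0,\la T)$ for every $\la\ge1$.

We use the notation \eqref{notation} and \eqref{S} with $f=F(t,x,\cdot)$. By the layer cake formula, \eqref{norm} implies that for all $t$, $x_0$ and $r>0$,
\begin{equation}\label{Hp}
\int_{\R^3}H^p\,dx\le CM^3\quad(1\le p\le8/3),\qquad \int_{B_r(x_0)}H\,dx\le CMr^2 .
\end{equation}

\begin{lemma}\label{local}
Let $F$ be a classical solution, $1\le a<a+\de\le2$, $0\le t_1<t_2<T$ and $0\le\chi\in C^1_c(\R^3)$. Then
\begin{align}\label{localest}
\Big(\int_{t_1}^{t_2}\!\!\int\chi^{4/3}D_{a+\de}\,dxdt\Big)^{3/4}
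&\le C\int\chi\,e_{a+\de}(t_1)\,dx\notag\\
&\quad+C\int_{t_1}^{t_2}\!\!\int\big(\chi S+|\na\chi|H\rho^{1/2}\big)\,dxdt .
\end{align}
\end{lemma}

\begin{proof}
The function $g=g_{a+\de}$ is locally Lipschitz. Its support in $v$ is bounded uniformly for $t\le t_2$ and $x\in\R^3$. Almost everywhere, $(\pa_t+v\cdot\na_x)g=\one_{\{g>0\}}Q(F,F)$. Thus for every polynomial $\varphi(v)$,
\begin{equation}\label{balance}
\pa_t\int g\varphi\,dv+\na_x\cdot\int vg\varphi\,dv=q[\varphi]:=\int_{\{g>0\}}Q(F,F)\varphi\,dv .
\end{equation}
Let $p\in\{1,v_1,v_2,v_3\}$. Applying \eqref{S} to $\varphi=2\jb v^2\pm p$, we find
\[
|q[p]|\le S-2q[\jb v^2].
\]
Multiply by $\chi$, integrate, and use \eqref{balance} with $\varphi=\jb v^2$. By \eqref{ea},
\begin{equation}\label{TV}
\int_{t_1}^{t_2}\!\!\int\chi|q[p]|\,dxdt+2\int\chi\,e_{a+\de}(t_2)\,dx\le CX,
\end{equation}
where $X$ is the sum of the two integrals on the right of \eqref{localest}.

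Now consider $\A=\one_{(t_1,t_2)}(t)\chi(x)\A[g]$ on $\R_t\times\R^3_x$. By \eqref{balance}, the divergence of the row indexed by $p$ is
\[
(\de_{t=t_1}-\de_{t=t_2})\,\chi\int gp\,dv+\one_{(t_1,t_2)}\Big(\chi q[p]+\na\chi\cdot\int vgp\,dv\Big),
\]
where $\de_{t=t_i}$ are Dirac masses. Its total variation is at most $CX$, by \eqref{TV} and \eqref{ea}. Lemma \ref{serre} completes the proof.
\end{proof}

For an $M$-normalized solution we have $g_a(0)=0$, and we extend $g_a$, $e_a$ and $D_a$ by zero to $t<0$. For $t<T$ and $L>0$, define
\[
Y_a(t;L)=Y_a[F](t;L):=\int_{t-L}^t\int_{\R^3}D_a\,dxd\tau .
\]
Since $D$ is homogeneous of degree $4/3$,
\begin{equation}\label{Yscale}
Y_1[F_{2\la}](2t;2L)=2^{8/3}\,Y_2[F_\la](t;L).
\end{equation}

The inequality $\al>5/6$ is equivalent to $4(1-\al)/(4\al-3)<2$. This is where the restriction $\ga>-1$ is needed. We fix $\beta$ and $\vartheta>0$ by
\begin{equation}\label{beta}
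\frac{4(1-\al)}{4\al-3}<\beta<2,\qquad 3\vartheta=\min\big\{2-\beta,\ (4\al-3)\beta-4(1-\al)\big\}.
\end{equation}

\begin{lemma}\label{step}
Let $F$ be $M$-normalized, $1\le a<a+\de\le2$ and $t<T$. Let $L\ge1$, $L'>0$ and $K\ge1$ satisfy $L+L'\le KL$. If
\[
Y_a(t-L';L)\le L^{-\beta}\qquad\text{and}\qquad Y_a(t;L+L')\le KL^{-\beta},
\]
then
\[
Y_{a+\de}(t;L')\le C\de^{-2N}K^{4/3}M^2L^{-\beta-\vartheta}.
\]
\end{lemma}

\begin{proof}
We may assume $t>0$. There is $\tau\in[t-L'-L,\,t-L']$ with $\int D_a(\tau)\,dx\le L^{-\beta-1}$. Put $t_1=\max\{\tau,0\}$. The same bound holds at $t_1$, because $D_a(0)=0$. By \eqref{ea}, \eqref{Hp} and the Cauchy--Schwarz inequality,
\[
\int e_{a+\de}(t_1)\,dx\le\int e_a(t_1)\,dx\le C\big(M^3L^{-\beta-1}\big)^{1/2}.
\]
Next we use H\"older's inequality and \eqref{Hp} with $p=\frac1{3(1-\al)}\in(2,\frac83]$, which give
\[
\int_{t_1}^t\!\int S\,dxd\tau\le C\de^{-N}\big(KL^{-\beta}\big)^\al\big(KLM^3\big)^{1-\al}.
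\]
Apply Lemma \ref{local} with $\chi(x)=\chi_0(x/j)$, where $0\le\chi_0\le1$ and $\chi_0=1$ near the origin, and let $j\to\infty$. The term with $\na\chi$ vanishes in the limit, since $H\rho^{1/2}\le CH^{3/2}$ is integrable. We obtain
\[
Y_{a+\de}(t;L')\le CM^2L^{-\frac23(\beta+1)}+C\de^{-\frac43N}K^{\frac43}M^{4(1-\al)}L^{-\frac43(\al\beta-(1-\al))}.
\]
By \eqref{beta}, both powers of $L$ are at most $L^{-\beta-\vartheta}$.
\end{proof}

\section{From non-concentration to pointwise bounds}

In this section $F$ is $M$-normalized. Set
\[
L_0=(C_1M^2)^{1/\vartheta},
\]
where the constant $C_1\ge1$ is fixed in Lemmas \ref{up} and \ref{DG}. For $0\le t<T$ and $\la\ge1$, we call the pair $(t,\la)$ \emph{quiet} if
\begin{equation}\label{quiet}
Y_1[F_\la](\la t;2L_0)\le L_0^{-\beta}.
\end{equation}
This is a smallness condition on the part of $F$ above $\la w$ during the time interval $[t-2L_0/\la,\,t]$.

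\subsection{Two iterations}
The first iteration moves to higher levels at a fixed time.

\begin{lemma}\label{up}
If $C_1$ is large enough and $(t,\la)$ is quiet, then $(t,2^j\la)$ is quiet for every integer $j\ge0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{step} to $F_\la$ at time $\la t$, with $a=\de=1$, $L=L'=L_0$ and $K=2$. Together with \eqref{Yscale}, it gives
\[
Y_1[F_{2\la}](2\la t;2L_0)\le CM^2L_0^{-\beta-\vartheta}=\frac C{C_1}L_0^{-\beta}.
\]
So $(t,2\la)$ is quiet if $C_1\ge C$, and we conclude by induction.
\end{proof}

The second is a De Giorgi iteration in which the time intervals grow. This is why the final bound does not depend on $T$.

\begin{lemma}\label{DG}
If $C_1$ is large enough and $(t,\la)$ is quiet for every $t\in[0,T)$, then $F\le2\la w$ on $[0,T)\times\R^6$.
\end{lemma}

\begin{proof}
Replacing $F$ by $F_\la$, we may take $\la=1$. Fix an integer $K_0$ with $K_0^\vartheta\ge2^{2N}$, and put $a_n=2-2^{-n}$ and $L_n=K_0^nL_0$. We claim that
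\begin{equation}\label{ind}
Y_{a_n}(t;L_n)\le L_n^{-\beta}\qquad\text{for all }t<T .
\end{equation}
For $n=0$ this follows from \eqref{quiet}. Assume \eqref{ind} for some $n$. An interval of length $L_n+L_{n+1}$ is the union of $K_0+1$ intervals of length $L_n$. So Lemma \ref{step} applies with
\[
a=a_n,\qquad \de=2^{-n-1},\qquad L=L_n,\qquad L'=L_{n+1},\qquad K=K_0+1 .
\]
It gives
\[
Y_{a_{n+1}}(t;L_{n+1})\le C\,2^{2Nn}K_0^{-n\vartheta}M^2L_0^{-\vartheta}L_n^{-\beta}\le\frac{CK_0^\beta}{C_1}L_{n+1}^{-\beta},
\]
with $C$ independent of $n$ and $C_1$. This proves \eqref{ind} for $n+1$ if $C_1\ge CK_0^\beta$.

Since $D_2\le D_{a_n}$ and $L_n\to\infty$, it follows that $D_2=0$ almost everywhere. By Lemma \ref{det} and continuity, $g_2\equiv0$.
\end{proof}

\subsection{Quiet pairs from the mass density}
We now show that quiet pairs can be recognized from the density at one time and one scale.

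\begin{lemma}\label{start}
There is a constant $C_2\ge1$ with the following property. Put
\[
U=(2M)^{C_2},\qquad \eta=U^{-3},\qquad \la_*=4L_0U .
\]
Suppose that for some $t_0\in[0,T)$ and $0<r\le1$,
\begin{equation}\label{noconc}
\sup_{x_0}\int_{B_r(x_0)}\rho(t_0,x)\,dx\le\eta r^2 .
\end{equation}
Then $(t,\la_*/r)$ is quiet for every $t\in[0,T)$ with $|t-t_0|\le\eta r$.
\end{lemma}

\begin{proof}
{\it Step 1. Propagation of \eqref{noconc}.} Fix $x_0$, and let
\[
\phi(x)=\jb{(x-x_0)/r}^{-4},\qquad I(t)=\int\phi\,\rho(t)\,dx .
\]
Cover $\R^3$ by balls of radius $r$ with bounded overlap. By \eqref{noconc}, \eqref{Hp} and $h\le1+H$,
\[
I(t_0)\le C\eta r^2,\qquad \int\phi\,h(t)\,dx\le C(r^3+Mr^2)\le CMr^2 .
\]
Since $k\ge6$, splitting at $|v|=U$ gives $\int|v|F\,dv\le U\rho+CU^{-2}h$. Also $|\na\phi|\le4\phi/r$. Hence \eqref{mass} yields
\[
|I'(t)|\le\frac{4U}rI(t)+CMU^{-2}r .
\]
By Gronwall's inequality in both time directions,
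\begin{equation}\label{It}
I(t)\le CMU^{-3}r^2\qquad\text{for }t\in[0,T),\ |t-t_0|\le r/U .
\end{equation}

Put $\la=2L_0U/r$, so that $3/\la\le r$ and $r/U=2L_0/\la$. In the rest of the proof, $\rho$, $H$ and $D_2$ refer to $F_\la$. After rescaling, \eqref{It} implies
\begin{equation}\label{zeta}
\sup_{y}\int_{B_3(y)}\rho(\tau,x)\,dx\le\zeta:=\frac{CML_0^2}U
\end{equation}
for all $\tau\in[0,\la T)$ with $|\tau-\la t_0|\le2L_0$.

\smallskip
\noindent{\it Step 2. Summation over unit cells.} Let $|t-t_0|\le\eta r$. We may assume $t>0$. Put $t_2=\la t$ and $t_1=\max\{0,t_2-L_0\}$. Since $\eta\le1/(2U)$, we have $|t_2-\la t_0|\le L_0$, so \eqref{zeta} holds on $[t_1,t_2]$. For $j\in\Z^3$ define
\[
X_j=\int_{B_3(j)}(H\rho^{1/2})(t_1)\,dx+\int_{t_1}^{t_2}\!\!\int_{B_3(j)}H\rho^{1/2}\,dxd\tau .
\]
By the Cauchy--Schwarz inequality, \eqref{zeta}, \eqref{Hp} and $H\rho^{1/2}\le CH^{3/2}$,
\[
\sup_jX_j\le CL_0(M^3\zeta)^{1/2},\qquad\sum_jX_j\le CL_0M^3 .
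\]
Fix $0\le\chi\in C_c^1(B_3)$ with $\chi=1$ on $[0,1]^3$. Apply Lemma \ref{local} with $a=\de=1$ and the cutoff $\chi(\cdot-j)$, using the second bounds in \eqref{S} and \eqref{ea}. The right-hand side of \eqref{localest} is then at most $CX_j$. Summing over $j$,
\[
Y_2[F_\la](\la t;L_0)\le C\sum_jX_j^{4/3}\le CL_0^{4/3}M^{7/2}\zeta^{1/6}.
\]
Recall that $L_0$ is bounded by a fixed power of $2M$. So if $C_2$ is large enough, independently of $M$, the last expression is at most $2^{-8/3}L_0^{-\beta}$. By \eqref{Yscale}, the pair $(t,2\la)=(t,\la_*/r)$ is quiet.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm1}]
Replacing $F$ by $F_{2\La}$, we may assume $\La=1/2$. For $\la\ge1$, Chebyshev's inequality and \eqref{hyp1} give
\[
|\{h(t)>\la\}|\le M^3(\la-1/2)^{-3}\le(2M)^3\la^{-3}.
\]
Thus $F$ is $2M$-normalized. Let $\eta$ and $\la_*$ be the constants of Lemma \ref{start} for $2M$. Both $\eta^{-1}$ and $\la_*$ are at most $CM^C$.

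Fix $t\in[0,T)$. We have $\rho(t)\le Ch(t)\le C+\phi$, where $\phi\ge0$ and $\|\phi\|_{L^3}\le CM$. Suppose that \eqref{noconc} fails at time $t$ for a radius $r=2^{-j}\le c\eta$, with $c$ small. Then
\[
4^j\sup_{x_0}\int_{B_{2^{-j}}(x_0)}\phi\,dx\ge\eta/2 .
\]
By Lemma \ref{hardy}, this happens for at most $C(M/\eta)^3$ values of $j$. Hence there is an integer $J\le CM^C$, independent of $t$, such that \eqref{noconc} holds at time $t$ with $r=2^{-j}$ for some $0\le j\le J$.

By Lemma \ref{start}, $(t,2^j\la_*)$ is quiet, and by Lemma \ref{up} so is $(t,2^J\la_*)$. This is true for every $t\in[0,T)$. Lemma \ref{DG} now gives
\[
F\le2^{J+1}\la_*w\le\tfrac12\exp(CM^C)\,w,
\]
which is \eqref{concl1}. The last assertion of the theorem follows from the pointwise bound $(h-\La)_+\le\|g\|_{L^\infty_{v,k}}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $c=1/(2C)$, where $C$ is the constant in \eqref{concl1}. If the upper limit is finite, there are $t_0<T$ with $T-t_0<e^{-1}$ and $K\ge1$ such that
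\[
\|(h(t)-\La)_+\|_{L^3_x}\le K|\log(T-t)|^c\qquad\text{for }t_0\le t<T .
\]
This remains true if $\La$ is increased, so we may assume $\|F(t_0)\|_{L^\infty_xL^\infty_{v,m}}\le\La$. Theorem \ref{thm1} on $[t_0,t)$, together with continuity, gives
\[
\|F(t)\|_{L^\infty_xL^\infty_{v,m}}\le\La\exp\big(CK^C|\log(T-t)|^{1/2}\big).
\]
The right-hand side is integrable on $[t_0,T)$, and $m\ge3+\ga$. By \eqref{GHS}, $\|F(t)\|_{L^\infty_xL^\infty_{v,k}}$ is bounded on $[0,T)$. So $T$ is not a singular time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The statement is invariant under \eqref{scaling}, so we may take $\La=1$. Then \eqref{hyp2} says that $F$ is $M$-normalized. Let $\eta=(2M)^{-3C_2}$ and $\la_*$ be as in Lemma \ref{start}.

Suppose that \eqref{concl2} fails at a time $t_0$, for a radius $r$ with $(T-t_0)/\eta\le r\le1$. By Lemmas \ref{start} and \ref{up}, the pair $(t,2^j\la_*/r)$ is quiet for all $t\in[t_0,T)$ and all $j\ge0$. Choose $j$ so large that $\la=2^j\la_*/r$ exceeds the supremum of $h$ on $[0,t_0]\times\R^3$. For $t\le t_0$ the left-hand side of \eqref{quiet} then vanishes. Thus $(t,\la)$ is quiet for every $t\in[0,T)$, and Lemma \ref{DG} gives $F\le2\la w$. This contradicts the assumption that $T$ is singular, and proves \eqref{concl2}.

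If $r\le\eta/10$, then $|B_r|\le\eta r^2/2$. So \eqref{concl2} implies
\[
4^j\sup_{x_0}\int_{B_{2^{-j}}(x_0)}(\rho(t)-1)_+\,dx\ge\frac\eta2\qquad\text{whenever}\quad\frac{T-t}\eta\le2^{-j}\le\frac\eta{10}.
\]
Counting these $j$ and applying Lemma \ref{hardy}, we obtain
\[
\|(\rho(t)-1)_+\|_{L^3_x}^3\ge c\eta^3\Big(\log_2\frac{\eta^2}{10(T-t)}-1\Big).
\]
Letting $t\to T$ gives \eqref{concl3}.
\end{proof}

\end{document}
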